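# The isoperimetric problem in a Euclidean slab

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the isoperimetric regions of the slab $[0,1]\times\mathbb R^n$ for all $n\ge 8$ and all volumes. For $n=8$, the case left open by Pedrosa and Ritoré in 1999, they are half-balls and cylinders. For $n\ge9$, unduloids minimize on exactly one interval of volumes, and the minimizer is unique except at one or two transition volumes. Every stable cylinder is a global minimizer if and only if $n\ge11$. We also prove a monotonicity conjecture of Hartley. The proofs rest on an exact formula for the period of a Delaunay hypersurface.

## 1. Introduction

Let $n\ge2$. We minimize perimeter in the open slab $(0,1)\times\mathbb R^n$ among sets of given volume. **All volumes and areas are divided by $\omega_n$**, the volume of the unit ball of $\mathbb R^n$. Uniqueness is meant up to null sets and isometries of the slab. Let $I(v)$ be the least perimeter for volume $v$. We use the following known reduction.

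**Fact** ([PR]; see also [R]). *Minimizers exist for every volume. Each is a half-ball centred on a wall, a solid cylinder $[0,1]\times B^n_\rho$, or the region bounded by a Delaunay unduloid whose axis is normal to the walls and which meets them orthogonally.*

Only a single half-period of an unduloid can minimize. Indeed, if the profile has $j\ge2$ half-periods, stretching one of them axially to fill the slab preserves volume and strictly decreases area.

The half-ball of radius $1$ has volume $\kappa=\int_0^1(1-x^2)^{n/2}dx$. Half-balls (for $v\le\kappa$) and cylinders of volume $v$ have areas
$$I_b(v)=(n+1)\kappa^{1/(n+1)}v^{n/(n+1)},\qquad I_c(v)=nv^{(n-1)/n}.$$
A cylinder is stable exactly when $v$ is at least the Plateau–Rayleigh volume $v_{\rm st}=(\sqrt{n-1}/\pi)^n$.

### Previous results

- For $n\le7$ all unduloids are unstable, so the minimizers are half-balls and cylinders. This is due to Athanassenas [A] and Vogel [V] for $n=2$, and to Pedrosa and Ritoré [PR] in general.
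- For $n\ge9$ some unduloid is a minimizer [PR]. That argument does not identify the minimizing unduloids or the set of their volumes.
- The case $n=8$ was left open in [PR] and is still recorded as open in [B]. Computations of Hartley [H2] and Koiso–Miyamoto [KM] indicate that stable unduloids exist there, so an instability argument is not expected to work. Hartley's plots also suggest that they do not minimize.
- Nearly cylindrical unduloids are stable if and only if $n\ge11$ [H1, LXX]. The behaviour of the whole family was studied numerically in [KM].

### New results

**Theorem A.** *Let $n=8$. Every unduloid has strictly larger area than the cylinder of the same volume. Hence, with $v_*=(8/9)^{72}(315/128)^8$, the minimizer is a half-ball for $v<v_*$ and a cylinder for $v>v_*$. At $v_*$ these two are the only minimizers.*

**Theorem B.** *Let $n\ge9$. There are $0<v_1<v_2$ with the following properties.*

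1. *For $v\ne v_1,v_2$ the minimizer is unique. It is a half-ball if $v<v_1$, an unduloid if $v_1<v<v_2$, and a cylinder if $v>v_2$.*
2. *At $v_1$ there are exactly two minimizers, a half-ball and an unduloid.*
3. *If $n=9$ or $10$, then $v_2>v_{\rm st}$. At $v_2$ there are exactly two minimizers, an unduloid and a cylinder.*
4. *If $n\ge11$, then $v_2=v_{\rm st}$, and the cylinder is the only minimizer at $v_2$. Thus every stable cylinder is the unique global minimizer for its volume.*

Section 7 characterizes $v_1$ and $v_2$ by scalar equations.

**Theorem C** (conjectured in [H2]). *Let $n\ge2$ and fix the mean curvature. The volume enclosed by a half-period of an unduloid is a strictly decreasing function of the ratio of neck radius to bulge radius.*

### Method

We follow the scheme that Musso and Pámpano [MP] use for $1/2$-elasticae. A conservation law gives a family of algebraic phase curves, and the global problem becomes a question about one complete hyperelliptic integral, the period map. In [MP], the limits of this map at the ends of the family give existence theorems.

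We need control along the whole family. We obtain it by showing that the Laplace transform of the period is a quotient of Gamma functions. Such formulas for periods are classical in other settings (see [T]). Writing a Gamma quotient as the exponential of a Laplace transform is a standard device for infinitely divisible laws (see [KP]).

All numerical inequalities below are evaluations of elementary functions at stated points.

## 2. Unduloids

Put $q=n/(n-1)$, so that $1/n+1/q=1$. Normalize the sum of the principal curvatures to be $n-1$. The profile $r(x)$ of an unduloid satisfies the conservation law
$$nr^{n-1}c-(n-1)r^n=F,\qquad c=(1+r_x^2)^{-1/2},\qquad 0<F<1. \tag{1}$$
It oscillates between the two positive roots $r_-<r_+$ of $nr^{n-1}-(n-1)r^n=F$. Write $F=e^{-nt}$ with $t>0$. The ratio $r_-/r_+$ decreases strictly with $t$.

Regard $c$ as a function of $r$ through (1). The axial length, volume and area of a half-period are
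$$L=\int_{r_-}^{r_+}\frac{c\,dr}{\sqrt{1-c^2}},\qquad V=\int_{r_-}^{r_+}\frac{r^nc\,dr}{\sqrt{1-c^2}},\qquad A=\int_{r_-}^{r_+}\frac{nr^{n-1}dr}{\sqrt{1-c^2}}.$$
They are smooth functions of $t$.

Let $W=\int_{r_-}^{r_+}nr^{n-1}\sqrt{1-c^2}\,dr>0$. By (1), $A=W+(n-1)V+FL$. Since $c_r=(1-Fr^{-n})/q$, integration by parts gives $qW=V-FL$. Since $dF=nr^{n-1}dc$ at fixed $r$, Tonelli's theorem gives $W=\int_F^1L\,dF$. With primes denoting $d/dt$, it follows that
$$V=FL+qW,\qquad nA=(n^2-1)V+FL, \tag{2}$$
$$W'=nFL,\qquad V'=F(L'+qL),\qquad A'=(n-1)V'+FL'. \tag{3}$$

Rescaled to the unit slab, the unduloid has volume $v(t)=V/L^{n+1}$ and area $a(t)=A/L^n$. From (2), (3) and $0<FL<V$ we get
$$a'=(n-1)Lv',\qquad \frac{a'}a=\theta\,\frac{v'}v,\qquad \theta:=\frac{(n-1)V}{A}\in\Big(\frac{n-1}n,\frac n{n+1}\Big). \tag{4}$$

## 3. The period formula

Let
$$b(x)=\frac1{e^x-1}-\frac1x+\frac12=\sum_{j\ge1}\frac{2x}{x^2+4\pi^2j^2}.$$
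This function is positive and increasing for $x>0$, since $b'(x)=x^{-2}-(2\sinh(x/2))^{-2}$. Define
$$\begin{aligned}\nu_n(t)&=b(nt)+b(qt)+2b(2t)-2b(t)+e^{-t}-1\\&=\frac1{e^{nt}-1}+\frac1{e^{qt}-1}-\frac1{e^t-1}+\frac{e^{-2t}}{1+e^{-t}},\end{aligned} \tag{5}$$
and put $f=f_n=\nu_n(t)/t$. The function $f$ is smooth on $[0,\infty)$, decays exponentially, and satisfies
$$f(0)=\frac{n^2-10n+10}{12(n-1)}. \tag{6}$$
We write $*$ for convolution on $[0,\infty)$ and a hat for the Laplace transform.

**Proposition 1.** *Let $\ell=\pi/\sqrt{n-1}$ and $P=L/\ell$. Then*
$$P(t)=1+\int_0^tp,\qquad p=\sum_{j\ge1}\frac{f^{*j}}{j!}. \tag{7}$$
*Moreover, $u\widehat P(u)=e^{\widehat f(u)}=N(u)$ for $\operatorname{Re}u>0$, where*
$$N(u)=\frac{\sqrt{nq}}2\Big(\frac{n^{1/n}q^{1/q}}2\Big)^u\frac{\Gamma(1+u/n)\,\Gamma(1+u/q)}{\Gamma(\frac{1+u}2)\,\Gamma(\frac{3+u}2)}. \tag{8}$$

*Proof.* For $u>0$, the transform $\widehat L(u)=\frac1n\int_0^1F^{u/n-1}L\,dF$ is a double integral in $(r,F)$. Substitute $r=qcs$. The domain becomes $(c,s)\in(0,1)^2$. With $K=nq^{n-1}$ we have
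$$F=Kc^ns^{n-1}(1-s),\qquad dF\,dr=qKc^ns^{n-1}\,dc\,ds.$$
The variables separate:
$$\widehat L(u)=\frac{K^{u/n}}{n-1}\int_0^1\frac{c^{u+1}dc}{\sqrt{1-c^2}}\int_0^1s^{u/q}(1-s)^{u/n-1}ds.$$
Euler's Beta integral and the duplication formula give $u\widehat L=\ell N$. The duplication formula also gives
$$N(u)=\frac{\sqrt{nq}\,(2n^{1/n}q^{1/q})^u}{\pi(u+1)}\cdot\frac{\Gamma(1+u/n)\Gamma(1+u/q)\Gamma(1+u/2)^2}{\Gamma(1+u)^2}.$$
Insert Binet's formula
$$\Gamma(1+x)=\sqrt{2\pi x}\,(x/e)^x\exp\int_0^\infty e^{-xt}b(t)\frac{dt}t.$$
The result is
$$N(u)=\frac u{u+1}\,e^{\widehat h(u)},\qquad h(t)=\frac{b(nt)+b(qt)+2b(2t)-2b(t)}t>0. \tag{9}$$
The Laplace transform of $(e^{-t}-1)/t$ is $\log\frac u{u+1}$, so $N=e^{\widehat f}$. Uniqueness of Laplace transforms gives (7), and the identities extend analytically to $\operatorname{Re}u>0$. ∎

**Proof of Theorem C.** By (9), $1+\widehat p+\widehat P=(u+1)\widehat P=e^{\widehat h}$. Hence $p+P=\sum_{j\ge1}h^{*j}/j!>0$. As $q>1$, (3) gives $V'>0$. ∎

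Put $Y=V/\ell$. By (2), (3) and the preceding proof,
$$Y(0)=1,\qquad Y'=F(p+qP),\qquad Y\ge\max(1,FP). \tag{10}$$

As $t\to0$ we have $L\to\ell$ and $W\to0$. As $t\to\infty$ we have $L\to\ell N(0)=q$ and $W\to\kappa q^n$. By (2),
$$(v,a)\to(v_{\rm st},I_c(v_{\rm st}))\quad(t\to0),\qquad (v,a)\to(\kappa,I_b(\kappa))\quad(t\to\infty). \tag{11}$$

## 4. Elementary bounds

**Lemma 2.**

(i) *For fixed $t>0$, $f_n(t)$ increases with $n$. Also $|\nu_n|\le\frac12$ and $-\frac12e^{-t}\le f_n(t)\le e^{-3t/2}/(2t)$.*

(ii) *For $x>0$,*
$$\frac5{60+x^2}\le\frac{b(x)}x\le\frac{140+x^2}{1680+40x^2}\le\frac1{12},\qquad -\frac x{360}\le\Big(\frac{b(x)}x\Big)'\le0.$$

(iii) *Write $f_n(t)=b(nt)/t+g_n(t)$. For $n\ge8$ and $0\le t\le1$,*
$$-\frac{t^4}{120}\le g_n(t)-\Big[\frac q{12}-\frac56+\frac t2-\Big(\frac{67}{360}+\frac{q^3}{720}\Big)t^2+\frac{t^3}{24}\Big]\le0.$$
*In particular, $g_n\le0$ and $f_n\le n/12$ on $[0,1]$.*

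*Proof.* (i) The function $\phi(s)=1/(e^{t/s}-1)$ is convex, because $\phi'(s)=t^{-1}(y/\sinh y)^2$ with $y=t/(2s)$. So $\phi(1/n)+\phi(1-1/n)$ increases with $n\ge2$. Taking $n=2$ and $n\to\infty$ in (5) gives
$$-e^{-t}\tanh(t/2)\le\nu_n\le \frac{e^{-2t}}{1+e^{-t}}.$$
The stated bounds follow.

(ii) We have $2b(2y)=\coth y-1/y$, which has Lambert's continued fraction $y/(3+y^2/(5+y^2/(7+\cdots)))$. Its convergents give the first bounds. The derivative bounds follow by differentiating the series for $b(x)/x$ and using $\zeta(4)=\pi^4/90$.

(iii) Use the Taylor series of $e^{-t}$ together with
$$b(qt)=\frac{qt}{12}-\frac{(qt)^3}{720}+\frac{(qt)^5}{30240}-\cdots,\qquad 2b(2t)-2b(t)=\frac t6-\frac{7t^3}{360}+\frac{31t^5}{15120}-\cdots.$$
For $t\le1$ these series alternate with decreasing terms. Hence the remainder in (iii) lies between $-t^4/120$ and $t^4\big(\frac{q^5}{30240}+\frac{31}{15120}-\frac1{120}+\frac1{720}\big)\le0$. ∎

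## 5. Proof of Theorem A

In this section $n=8$.

**Lemma 3.** *We have $f\le0$ on $[0,0.2]\cup[0.75,\infty)$, and $f\le0.01$ everywhere.*

*Proof.* On $[0,0.75]$, Lemma 2(ii) and (iii) give
$$f\le U:=\frac{49}{105+160t^2}-0.538+\frac t2-0.188t^2+\frac{t^3}{24}.$$
Let $M=(0.01-U)(105+160t^2)$. With $y=t-0.4$,
$$\begin{aligned}M&=8.54-52.5t+107.42t^2-84.375t^3+30.08t^4-\tfrac{20}3t^5\\&=0.0289\ldots-(0.2168\ldots)y+(30.780\ldots)y^2-(46.913\ldots)y^3+(16.746\ldots)y^4-\tfrac{20}3y^5.\end{aligned}$$
For $y<0$ every term is positive. For $0\le y\le0.35$ we have $M\ge0.028-0.22y+14y^2>0$. So $U<0.01$ on $[0,0.75]$.

For $t\le0.2$ we have $M>30y^2\ge1.2>0.01(105+160t^2)$. Hence $U<0$ there.

Now let $t\ge0.75$ and $k=e^{-t}$. By (5),
$$(e^t-1)\nu_8=\frac{e^t-1}{e^{8t}-1}+\frac{e^t-1}{e^{8t/7}-1}+\frac{k(1-k)}{1+k}-1.$$
The first term decreases in $t$ and is less than $0.003$ at $t=0.75$. The logarithmic derivative of $(e^x-1)/x$ is $\frac12+b(x)$, which is at least $0.56$ for $x\ge0.75$. So the second term is at most $\frac78e^{-0.08t}<0.8241$. The third term is at most $3-2\sqrt2<0.1716$. The three bounds sum to less than $1$, so $\nu_8<0$. ∎

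Put $\varepsilon(t)=1-F=1-e^{-8t}$ and
$$D(t)=\frac1{P(t)}\int_0^t\varepsilon\,p.$$

**Lemma 4.** $D\le0.0073\,\varepsilon^2$.

*Proof.* Write $f_+=\max(f,0)$. Lemma 3 gives $\int_0^\infty f_+\le0.0055$. Also
$$\int_0^\infty f=\log N(0)=\log\frac8{\pi\sqrt7}>-0.039.$$
Thus $\|f\|_1<0.05$, and (7) gives $P\ge2-e^{0.05}>0.948$.

We have $|f|\le\frac12$ and $\sum_{j\ge2}0.05^{j-1}/j!<0.026$. So (7) also gives
$$\int_0^t|p-f|\le0.026\min(t/2,\,0.05).$$
Consequently
$$\int_0^tp_+\le\begin{cases}0.013\,t,&0\le t\le0.2,\\ 0.0013+0.01(t-0.2),&0.2\le t\le0.75,\\ 0.0068,&t\ge0.75.\end{cases}$$
The function $\varepsilon$ is concave and increasing, with $\varepsilon(0)=0$, $\varepsilon(0.2)>0.79$ and $\varepsilon(0.75)>0.997$. Checking endpoints gives $\int_0^tp_+\le0.0069\,\varepsilon(t)$ for all $t$. Hence $D\le0.0069\,\varepsilon^2/0.948\le0.0073\,\varepsilon^2$. ∎

**Proof of Theorem A.** Since $W'=\varepsilon'L$ and $W(0)=0$, integration by parts gives $W/L=\varepsilon-D$. By (2),
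$$\frac VL=1+x,\qquad \frac AL=8+7x-D,\qquad\text{where } x=\frac{\varepsilon-8D}7>-1.$$
The claim $a>I_c(v)$ says that $A/L>8(V/L)^{7/8}$, that is,
$$D<\chi(x):=8+7x-8(1+x)^{7/8}.$$
By concavity of $(1+x)^{7/8}$ we have $\chi\ge0$. This settles the case $D<0$.

If $D\ge0$, Lemma 4 gives $0.9416\,\varepsilon/7\le x\le1/7$. The fourth derivative of $\chi$ is positive, so
$$\chi(x)\ge\tfrac7{16}x^2-\tfrac{21}{128}x^3\ge0.414\,x^2>0.0074\,\varepsilon^2>D.$$

The ratio of the area to that of the cylinder of equal volume does not depend on the number of half-periods. So the strict inequality holds for every unduloid, and none minimizes. Finally, $\kappa=128/315$, and $I_b/I_c$ is strictly increasing and equals $1$ at $v_*<\kappa$. The Fact completes the proof. ∎

## 6. The volume along the family for $n\ge9$

**Proposition 5.** *Let $n\ge9$. There are $0\le t_-<t_+<\infty$ such that $v'>0$ on $(0,t_-)\cup(t_+,\infty)$ and $v'<0$ on $(t_-,t_+)$. We have $t_-=0$ exactly when $n\ge11$. Moreover, $L'>0$ on $(0,t_+)$.*

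This is the pattern found numerically in [KM].

By (10), $v'=-\ell^{-n}P^{-n-2}S$, where
$$S=\big((n+1)Y-FP\big)p-qFP^2.$$
The coefficient of $p$ is at least $nY$. In particular, $S\ge0$ forces $p>0$. Wherever $p>0$, differentiation using (10) gives
$$\Big(\frac Sp\Big)'=\frac{qFP^2}{p^2}\,Q,\qquad Q=p'+np+(n-1)p\Big(\frac{2p}P+\frac{p^2}{P^2}\Big). \tag{12}$$

### 6.1. The range $t\le1/q$

We first show that
$$f_n(t)>\tfrac18e^{-7.5t}\qquad(0.15\le t\le1/q). \tag{13}$$
We have $1/q\le0.9$ for $n=9,10$, and $1/q<1$ always. By Lemma 2(i), it suffices to treat $f_9$ on $[0.15,0.9]$ and $f_{11}$ on $[0.9,1]$.

By Lemma 2(iii), $g_9\ge G$ and $g_{11}\ge G-0.0021$, where
$$G(t)=-0.7396+\frac t2-0.1881t^2+\frac{t^3}{24}-\frac{t^4}{120}.$$
This polynomial is concave on $[0,1]$, with $G(0.5)>-0.532$, $G(0.9)>-0.4171$ and $G(1)>-0.395$.

*On $[0.15,0.5]$.* Lemma 2(ii) gives $b(9t)/t\ge0.75/(1+1.35t^2)$. Using $1/y\ge1.7-0.85^2y$, we get
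$$f_9\ge-0.007+t/2-0.92t^2.$$
This concave function equals $0.0473$ and $0.013$ at the endpoints. At those points the convex right side of (13) is below $0.041$ and $0.003$ respectively.

*On $[0.5,0.9]$.* For $t\ge0.5$ we have $\frac18t^2e^{-7.5t}<0.0008$. By concavity, $g_9\ge-0.676+0.2876t$ on this interval. Since $b(x)\ge\frac12-\frac1x$,
$$t^2f_9\ge-\tfrac19+\tfrac t2-0.676t^2+0.2876t^3.$$
The derivative of this cubic is positive at $0.5$ and negative at $0.9$, so its minimum is at an endpoint. Both endpoint values exceed $0.0009$.

*On $[0.9,1]$.* Here $g_{11}\ge-0.67+0.27t$, so
$$t^2f_{11}\ge-\tfrac1{11}+\tfrac t2-0.67t^2+0.27t^3.$$
This cubic decreases on the interval and exceeds $0.009$ at $t=1$. This proves (13).

Next, (5) and Lemma 2(ii) give
$$f_n'(t)\ge\frac12-\Big(\frac13+\frac{n^3+q^3+16}{360}\Big)t.$$
Together with (6), this yields the following on $[0,0.15]$:

- For $n=9,10$, we have $f'\ge\frac12-3.2t>0$ and $f>0$.
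- For $n\ge11$, we have $f_n\ge f_{11}\ge0.175+\frac t2-2.1t^2>\frac1{n-1}$.

Thus $0<f\le n/12$ on $[0,1/q]$ for every $n\ge9$. By (7), $p\ge f$ and $P\le e^{nt/12}$ there. Hence
$$S\ge n\Big(f-\frac{e^{-5nt/6}}{n-1}\Big).$$
By (13), $S>0$ on $[0.15,1/q]$. If $n\ge11$, then $S>0$ on $[0,0.15]$ too, and we set $t_-=0$.

Let $n=9$ or $10$. On $[0,0.15]$ the function $f$ is positive and increasing, so all its convolution powers increase there. Thus $p'\ge0$ and $Q>0$. By (12), $S/p$ is strictly increasing on this interval. Since
$$S(0)=\frac{n(n^2-10n-2)}{12(n-1)}<0,$$
$S$ has exactly one zero $t_-$ in $[0,1/q]$, where it passes from negative to positive.

### 6.2. The range $t\ge1/q$

Put $z=e^{-qt}$, so that $z\le e^{-1}$ and $F=z^{n-1}$. Put $N_2=N(2q)$.

**Lemma 6.** *For $n\ge9$ and $t\ge1/q$, we have $p'+qp\le-z^2/(10N_2)$. Also $p<0$ for large $t$.*

*Proof.* Euler's reflection formula applied to (8) gives
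$$N(w)N(-w)=\frac{w^2}{1-w^2}\,\Theta(w),\qquad \Theta(w)=\frac{\cos^2(\pi w/2)}{\sin(\pi w/n)\sin(\pi w/q)}. \tag{14}$$
On $\operatorname{Re}w\ge0$, both $N$ and $1/N$ are bounded, because $N=e^{\widehat f}$ with $f\in L^1$. By (14), $N$ is bounded on $|\operatorname{Im}w|\ge1$.

For $\operatorname{Re}w>0$ we have $|N'/N|=|\widehat{\nu_n}|\le1/(2\operatorname{Re}w)$. Therefore
$$\frac{N_2}{|N(x+iy)|}\le\Big(\frac x{2q}\Big)^{1/2}e^{|y|/(2x)}\qquad(x\ge2q). \tag{15}$$

Let $\mathcal C$ be the boundary of the half-strip $\{\operatorname{Re}w\ge6.5q,\ |\operatorname{Im}w|\le1\}$. Start from the inversion formula
$$P(t)=\frac1{2\pi i}\int_{1-i\infty}^{1+i\infty}N(u)e^{ut}\frac{du}u.$$
By Jordan's lemma we may move the contour to $\{-w:w\in\mathcal C\}$. Since $n\ge8q$, the poles crossed are $0$ and the simple poles $-q,\dots,-6q$. We compute the residues from (14) and differentiate in $t$. With $\mathcal C$ suitably oriented, this gives
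$$p=\sum_{j=1}^6(-1)^jr_jz^j+\frac1{2\pi i}\int_{\mathcal C}N(-w)e^{-wt}dw,$$
where
$$r_j=\frac{q}{2\pi N(jq)}\cdot\frac{j^2q^2}{j^2q^2-1}\cdot\begin{cases}\tan\frac{\pi j}{2(n-1)},&j\text{ odd},\\[2pt] \cot\frac{\pi j}{2(n-1)},&j\text{ even}.\end{cases}$$
All six $r_j$ are positive. In particular, $p=-r_1z+O(z^2)$ is negative for large $t$.

Apply $d/dt+q$ and drop the negative terms with $j=4,6$:
$$p'+qp\le-qr_2z^2+2qr_3z^3+4qr_5z^5+R,\qquad R=\frac1{2\pi}\int_{\mathcal C}\big|(w-q)N(-w)e^{-wt}\big|\,|dw|.$$

*The residues.* Use (15), $1<q\le\frac98$, $q^2=nq/(n-1)$, and $\cot\frac\pi{n-1}\ge\frac{n-1}8\cot\frac\pi8$. These give
$$\begin{aligned}N_2\,qr_2&\ge\frac{nq}{16\pi}\cdot\frac{81}{65}\cot\frac\pi8>0.0598\,nq,\\ N_2\,2qr_3z&\le\frac{nq}{8\pi}\cdot\frac98\sqrt{\tfrac32}\;e^{-1}\tan\frac{3\pi}{16}<0.0135\,nq,\\ N_2\,4qr_5z^3&\le\frac{nq}{4\pi}\cdot\frac{25}{24}\sqrt{\tfrac52}\;e^{-3}\tan\frac{5\pi}{16}<0.0098\,nq.\end{aligned}$$

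*The remainder.* We claim that $|\Theta|\le n/4$ on $\mathcal C$. On the horizontal rays,
$$|\Theta|\le\frac{\cosh^2(\pi/2)}{(\pi/n)\sinh(8\pi/9)}<\frac n4.$$
On the vertical segment $w=6.5q+iy$, we have $|\sin(\pi w/q)|=\cosh(\pi y/q)$ and $|\sin(\pi w/n)|\ge\sin\frac{6.5\pi}{n-1}\cosh(\pi y/n)$. Log-convexity of $\cosh$ gives $\cosh^2(\pi y/2)\le\cosh(\pi y/n)\cosh(\pi y/q)$. By concavity of the sine on $[0,\pi]$,
$$|\Theta|\le\frac1{\sin\frac{6.5\pi}{n-1}}\le\frac{n-1}{8\sin(13\pi/16)}<\frac n4.$$

At a point of $\mathcal C$ with $\operatorname{Re}w=6.5q+s$, we also have
$$\Big|\frac{w^2}{1-w^2}\Big|\le1.025,\qquad |w-q|\le5.6\,q\,e^{s/5.6},\qquad \frac{N_2}{|N(w)|}\le\sqrt{3.25}\;e^{(1+s)/13}.$$
Since $t\ge8/9$, we have $\int_0^\infty e^{-(t-1/5.6-1/13)s}ds<1.58$. Hence
$$N_2R\le\frac{1+1.58}{\pi}\cdot1.025\cdot\frac n4\cdot5.6\,q\,\sqrt{3.25}\;e^{1/13}z^{6.5}<2.3\,nq\,z^{6.5}<0.026\,nq\,z^2.$$
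Finally, $0.0598-0.0135-0.0098-0.026>0.01$ and $nq>10$. ∎

**End of the proof of Proposition 5.** By Lemma 2(i) and (iii),
$$\int_0^\infty f_+\le\frac12+\int_{6/n}^\infty\frac{e^{-3t/2}}{2t}\,dt\le0.7+\frac12\log\frac n9,\qquad \|f\|_1\le\int_0^\infty f_++\frac12.$$
Since $P\le e^{\|f\|_1}$ and $N_2\le e^{\int f_+}$, we get $P^2N_2\le e^{3.1}(n/9)^{3/2}$.

Suppose that $S(t)=0$ with $t\ge1/q$. Then $0<p\le FP^2/((n-1)Y)$. By (10), this implies both $p/P\le1/(n-1)$ and $p\le z^{n-1}P^2/(n-1)$. Using (12) and Lemma 6,
$$Q\le p'+qp+(n+1)p\le\frac{z^2}{N_2}\Big(-\frac1{10}+\frac54\,e^{6.1-n}\Big(\frac n9\Big)^{3/2}\Big).$$
The last term in the bracket decreases in $n$ and is below $0.07$ at $n=9$. So $Q<0$, and (12) gives $S'(t)<0$.

Thus $S$ has at most one zero on $[1/q,\infty)$. We know that $S(1/q)>0$. Also $S<0$ for large $t$, because $p<0$ there. So there is exactly one such zero $t_+$.

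Finally, $p>0$ on $(0,1/q]$ by §6.1, and on $[1/q,t_+)$ because $S>0$ there. ∎

## 7. Proof of Theorem B

Clearly $I\le I_c$, and $I(v)\le I_b(v)$ for $v\le\kappa$. We also have
$$I(v)<I_b(v)\qquad(v>\kappa). \tag{16}$$
To see this, intersect the slab with a ball of radius $\rho>1$ centred on a wall. The resulting set, of volume $v$ and area $a$, contains the cone over its spherical boundary. So $v\ge\rho a/(n+1)$. Also $a<(n+1)\kappa\rho^n$. Together these give $a^{n+1}/v^n<(n+1)^{n+1}\kappa$, which proves (16).

Define
$$\beta(t)=\log\frac{a(t)}{I_b(v(t))},\qquad \gamma(t)=\log\frac{a(t)}{I_c(v(t))}.$$
A minimizing unduloid must have $\beta\le0$ and $\gamma\le0$. By (4), $\gamma'$ has the sign of $v'$, and $\beta'$ has the opposite sign. By (11), $\gamma(0)=0$ and $\beta(\infty)=0$.

Proposition 5 now gives $\gamma>0$ on $(0,t_-]$ and $\beta>0$ on $[t_+,\infty)$. So every minimizing unduloid has $t\in(t_-,t_+)$. On this interval $v$ and $\gamma$ strictly decrease, and $\beta$ strictly increases.

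As observed in [PR], $I_b(\kappa)<I_c(\kappa)$ for $n\ge9$. This inequality is equivalent to $(1+1/n)^n\kappa<1$. It follows from $\kappa=63\pi/512$ for $n=9$, from $\kappa=256/693$ for $n=10$, and from $\kappa\le231\pi/2048<1/e$ for $n\ge11$.

By (16), $I<I_b<I_c$ at volumes slightly above $\kappa$. A minimizer of such a volume is therefore an unduloid, whose parameter $t_0\in(t_-,t_+)$ satisfies $\beta(t_0)<0$ and $\gamma(t_0)<0$. Consequently there are unique
$$t_c\in[t_-,t_0),\quad t_b\in(t_0,t_+)\qquad\text{with}\qquad\gamma(t_c)=0,\quad\beta(t_b)=0.$$
Set $v_1=v(t_b)$ and $v_2=v(t_c)$. Every minimizing unduloid has $t\in[t_c,t_b]$, and $v$ maps this interval bijectively onto $[v_1,v_2]$. We now compare the candidates listed in the Fact.

**Volumes $v_1<v<v_2$.** The unduloid with $t\in(t_c,t_b)$ has area below both $I_b$ and $I_c$. So it is the unique minimizer.

**Volumes $v\le v_1$.** We have $I_b(v_1)=a(t_b)<I_c(v_1)$. Hence $I(v_1)=I_b(v_1)$, and $v_1\le\kappa$ by (16). So exactly the half-ball and the unduloid with parameter $t_b$ minimize at $v_1$. Since $I_b/I_c$ is increasing, only the half-ball minimizes for $v<v_1$.

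**Volumes $v\ge v_2$.** We have $I_c(v_2)=a(t_c)<I_b(v_2)$. So only the cylinder minimizes for $v>v_2$. At $v_2$ the minimizers are the cylinder and, if $t_c>0$, the unduloid with parameter $t_c$.

If $n\ge11$, then $t_-=0$. Hence $t_c=0$ and $v_2=v_{\rm st}$.

If $n=9$ or $10$, then $t_c>t_->0$. Suppose that $v_2\le v_{\rm st}$. Then $v(s)=v_{\rm st}$ for some $s\in(t_-,t_c]$, and $v>v_{\rm st}$ on $(0,s)$. By (4) and Proposition 5,
$$a(s)-a(0)=(n-1)\int_0^sLv'\,dt=-(n-1)\int_0^sL'\,(v-v_{\rm st})\,dt<0.$$
So $\gamma(s)<0$, contradicting $\gamma\ge0$ on $[t_-,t_c]$. Thus $v_2>v_{\rm st}$. ∎

**Remark.** For $n\le8$, cylinders minimize exactly when $v\ge(n/(n+1))^{n(n+1)}\kappa^{-n}$. Direct evaluation for $2\le n\le8$ shows that this number exceeds $v_{\rm st}$. Hence every stable cylinder is a minimizer if and only if $n\ge11$.
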